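\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proofof}[1]{\noindent{\it Proof of #1.}}{\hfill$\square$\\\mbox{}}

\def\F{{\mathbb{F}}}
\def\free{{\mathcal{F}}}
\def\maps{{\mathcal{P}}}
\def\OO{{\mathcal{O}}}
\def\MM{{\mathcal{M}}}
\def\tr{{\mathrm{Tr}}}
\def\Id{{\mathrm{Id}}}
\def\rad{{\mathrm{rad}}}
\def\sgn{{\mathrm{sgn}}}

\begin{document}

\title[A Brian\c con--Skoda theorem for PI-algebras]
{A Brian\c con--Skoda theorem for PI-algebras and the nilpotency index of their nil subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 16R10. Secondary: 16R30, 16N40, 13A50, 13B22.}

\keywords{nil subalgebra, Jacobson radical, matrix invariant, integral closure, effective Nullstellensatz}

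\begin{abstract}
Let $A$ be an $m$-generated algebra with a polynomial identity of degree $d$, over an infinite field of any characteristic. We prove that every subalgebra, and even every multiplicatively closed subset, of $A$ with nil index $n$ is nilpotent of index at most $n$ times a polynomial in $m$ and $d$. This is deduced from a noncommutative Brian\c con--Skoda theorem, which determines the nilpotency index, up to a polynomial factor, from representations over discrete valuation rings. The same theorem makes the Razmyslov--Kemer--Braun theorem effective. It bounds the nilpotency index of the Jacobson radical by a single exponential in terms of the defining relations, and by a polynomial for relatively free algebras.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We work over an infinite field $\F$. Its characteristic is arbitrary, though we have mainly positive characteristic in mind. Algebras are associative and need not be unital. Let $\free_m=\F\langle x_1,\dots,x_m\rangle$ be the free unital algebra, and $\free_m^+$ the span of its non-empty words. An $m$-generated algebra is thus of the form $A=\free_m^+/\Gamma$. Its Jacobson radical is denoted by $J(A)$.

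Domokos \cite{domokos}, using a degree bound of Derksen and Makam \cite{derksen_makam} for matrix invariants, proved that an $m$-generated algebra with the identity $x^n=0$ is nilpotent of index at most $(m+2)n^4$. The qualitative fact behind this is a special case of the theorem of Razmyslov \cite{razmyslov}, Kemer \cite{kemer:80} and Braun \cite{braun}: \emph{the Jacobson radical of a finitely generated PI-algebra $A$ is nilpotent}. Since $A/J(A)$ embeds in a product of matrix algebras of bounded size over fields, every nil multiplicatively closed subset of $A$ is nilpotent as well. The index obtained in this way depends on $A$. Bounds for finitely generated nil algebras do not apply directly, because a subalgebra of $A$ need not be finitely generated, and in positive characteristic bounded nil index alone does not imply nilpotency.

For $m\ge 1$ and $d\ge 2$ put
\[t=(m+1)(3d^4)^5.\]
When $\mathrm{char}(\F)=p>0$, all statements below hold also with $t=9pd^8$. Our main result is the following.

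\begin{theorem}\label{thm:main}
Let $A$ be an $m$-generated algebra satisfying a polynomial identity of degree $d$. Let $S\subset A$ be closed under multiplication, and suppose that $s^n=0$ for all $s\in S$. Then every product of
\[n(m+1)t^{12}\]
elements of $S$ is zero.
\end{theorem}

In particular, the nil index and the nilpotency index of $J(A)$ differ by a factor that is at most polynomial in $m$ and $d$.

\begin{remark}
The monomials of positive degree in $\F[x_1,\dots,x_m]/(x_1^n,\dots,x_m^n)$ have a non-zero product of length $m(n-1)$. So the linear dependence on $n$ is optimal, and so is the linear dependence on $m$ that we get for a fixed positive characteristic. We have not optimized the other exponents. For $S=A$ the bound of \cite{domokos} is much better than ours, and it is used in our proof. We obtain nothing new on the exact index in that case, or on Kuzmin's conjecture.
\end{remark}

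Next we bound the nilpotency index of the radical in terms of a presentation. For commutative algebras this is the effective Nullstellensatz of Koll\'ar \cite{kollar}.

\begin{theorem}\label{thm:radical}
Let $A$ be defined by $m$ generators, any set of relations of degree at most $D$, and a non-empty set of non-trivial polynomial identities of degree at most $d$. Then $J(A)^N=0$ for
\[N=(m+1)t^{13}\Delta^{mt^2},\qquad\text{where }\Delta=t(D+2dt^2).\]
\end{theorem}

An exponential is unavoidable: the commutative algebra with relations $x_1^D=0$ and $x_{i}=x_{i+1}^D$ $(1\le i<m)$ has nilpotency index $D^m$. If there are only identities and no further relations, the bound becomes polynomial. Write $M_j$ for the algebra of $j\times j$ matrices, and $\Id(M_j)$ for the ideal of identities of $M_j(\F)$.

\begin{theorem}\label{thm:verbal}
Let $j\ge1$. Suppose that the $m$-generated algebra $A$ satisfies an identity of degree at most $d$ that fails in $M_{j+1}(\F)$. Then the values of $\Id(M_j)$ in $A$ form a nilpotent ideal of index at most $(3d+2)(m+1)t^{16}$.
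\end{theorem}

Suppose $A$ is relatively free of rank $m\ge2$, and $M_j(\F)$ is the largest matrix algebra in its variety. Then the ideal in Theorem~\ref{thm:verbal} is $J(A)$. The omitted case $j=0$ is the one treated in \cite{domokos}.

The three theorems are derived from one criterion. By an \emph{integral representation} of dimension $k$ we mean a unital homomorphism $\varrho:\free_m\to M_k(\OO)$, where $\OO\supset\F$ is a discrete valuation ring. Extend the valuation $\nu$ of $\OO$ to an algebraic closure of its field of fractions, and for $X\subset\free_m$ set
\[\nu_\varrho(X)=\inf\{\nu(\lambda)\mid \lambda\text{ is an eigenvalue of }\varrho(a)\text{ for some }a\in X\}\in[0,\infty].\]

\begin{theorem}\label{thm:bs}
Suppose that $\free_m^+/\Gamma$ satisfies a polynomial identity of degree $d$. Let $S\subset\free_m^+$ be closed under multiplication, and let $e$ be a positive integer such that
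\begin{equation}\label{eq:criterion}
\nu_\varrho(\Gamma)\le e\,\nu_\varrho(S)
\end{equation}
for all integral representations $\varrho$ of dimension less than $t$. Then every product of $e(m+1)t^{12}$ elements of $S$ belongs to $\Gamma$.
\end{theorem}

Conversely, if all products of $e$ elements of $S$ lie in $\Gamma$, then \eqref{eq:criterion} holds. For ideals $S,\Gamma$ in a commutative polynomial ring, the corresponding inequality says that $S^e$ is integral over $\Gamma$. So Theorem~\ref{thm:bs} is an analogue of the Brian\c con--Skoda theorem.

The proof also gives the following by-product.

\begin{theorem}\label{thm:type}
An $m$-generated algebra with an identity of degree $d$ satisfies all identities of $M_{t^4}(\F)$. If $\mathrm{char}(\F)=p>0$, then every algebra with an identity of degree $d$, finitely generated or not, satisfies all identities of the matrix algebra of size $(9pd^8)^4$.
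\end{theorem}

\begin{remark}\label{remark:earlier}
The closest earlier results known to us, besides \cite{domokos}, are these.
\begin{enumerate}
\item Belov and Rowen \cite{belov_rowen} give a complete combinatorial proof of the Razmyslov--Kemer--Braun theorem. It passes through a Capelli identity whose order is exponential in a power of $d$, and then through an induction on this order which doubles the index at each step.
\item Zubrilin \cite{zubrilin:fpm} proved that a finitely generated algebra satisfying the Capelli identities of order $k+1$ is representable modulo a nilpotent ideal of class at most $k$. This does not bound the index of the radical of the representable quotient.
\item Kemer \cite{kemer:95} proved that in positive characteristic every PI-algebra satisfies the multilinear identities of some matrix algebra.
\end{enumerate}
\end{remark}

In Section~\ref{sec:capelli} we obtain a Capelli identity of order $t$. Section~\ref{sec:filtration} uses it to filter the algebra by $t^3$ ideals, on whose factors matrix identities hold. In Section~\ref{sec:bs} we combine this with the Brian\c con--Skoda theorem for rings of matrix invariants, and prove Theorems~\ref{thm:bs}, \ref{thm:main} and \ref{thm:radical}. Section~\ref{sec:verbal} contains the proof of Theorem~\ref{thm:verbal}.

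\section{Capelli identities}\label{sec:capelli}

Let $B$ be a unital algebra. Denote by $\maps_r$ the span of the maps
\[B^r\to B,\qquad (z_1,\dots,z_r)\mapsto b_0z_{\pi(1)}b_1\cdots z_{\pi(r)}b_r\qquad(b_i\in B,\ \pi\in S_r).\]
These spaces are stable under permuting arguments, fixing some of the arguments, and multiplying arguments or values by fixed elements of $B$. Let $U_r$ be the span of the monomials $x_{\pi(1)}y_1\cdots y_{r-1}x_{\pi(r)}$, taken modulo the identities of $B$. The group $S_r$ acts on $U_r$ by permuting the $x_i$, and $\maps_r$ is a quotient of a direct sum of copies of $U_r$. We say that $B$ satisfies the \emph{Capelli identity of order $r$} if $\sum_\pi\sgn(\pi)\pi$ annihilates $U_r$. It then satisfies the Capelli identities of all higher orders.

\begin{proposition}\label{prop:capelli}
Let $A$ satisfy an identity of degree $d$, and let $B=\F\oplus A$ be obtained by adjoining a unit.
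\begin{itemize}
\item[(i)] If $\mathrm{char}(\F)=p>0$, then $B$ satisfies the Capelli identity of order $9pd^8$.
\item[(ii)] If $A$ is $m$-generated, then $B$ satisfies the Capelli identity of order $(m+1)(3d^4)^5$.
\end{itemize}
\end{proposition}

The existence of some Capelli identity is due to Kemer \cite{kemer:80}, \cite{kemer:95} in both cases. See also \cite[Section 4]{ceo} for related results on antisymmetrizers in positive characteristic.

Put $h=3d^4$. By the Regev--Latyshev bound \cite[Section 4.2]{giambruno_zaicev}, the $r$th codimension of $A$ is at most $(d-1)^{2r}$. Substituting $1$ for subsets of the variables, we see that the $r$th codimension of $B$ is at most $\sum_i\binom ri(d-1)^{2i}\le d^{2r}$. Hence
\begin{equation}\label{eq:small}
\dim U_r<d^{4r}.
\end{equation}
Write $S^\lambda$ for the Specht module. The mean hook length of the rectangle $(w^h)$ is $(w+h)/2$. For $w\ge h$ the hook formula and the inequality of the means therefore give
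\begin{equation}\label{eq:large}
\dim S^{(w^h)}\ge \frac{(hw)!}{w^{hw}}>\left(\frac h3\right)^{hw}=d^{4hw}.
\end{equation}

\begin{lemma}\label{lemma:smallp}
Let $\mathrm{char}(\F)=p>0$, and let $q$ be the least power of $p$ greater than $h$. Then $B$ satisfies the Capelli identity of order $r=h(q-1)$.
\end{lemma}

\begin{proof}
Suppose that the antisymmetrizer does not annihilate some $u\in U_r$. The antisymmetrizer spans the socle of a direct summand $P$ of $\F S_r$, the projective cover of the sign module. So $z\mapsto zu$ is injective on $P$.

Now $P$ has the same dimension as the projective cover of the trivial module. By Brauer reciprocity this dimension is $\sum_\lambda[S^\lambda:\F]\dim S^\lambda$. By \cite[Theorem 24.4]{james}, the module $S^{((q-1)^h)}$ has a trivial submodule. Thus $\dim U_r\ge\dim S^{((q-1)^h)}$, contrary to \eqref{eq:small} and \eqref{eq:large}.
\end{proof}

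\begin{lemma}\label{lemma:largep}
Let $A$ be generated by $a_1,\dots,a_m$, and put $r_0=(m+1)h^4$. If $\mathrm{char}(\F)=0$ or $\mathrm{char}(\F)>r_0$, then $B$ satisfies the Capelli identity of order $r_0$.
\end{lemma}

\begin{proof}
The algebras $\F S_r$ with $r\le r_0$ are semisimple. By \eqref{eq:small} and \eqref{eq:large}, the central idempotent $\varepsilon\in\F S_{h^2}$ belonging to $(h^h)$ annihilates $\maps_{h^2}$. Fix arguments and apply the branching rule. As in Amitsur and Regev \cite{amitsur_regev}, we get
\begin{equation}\label{eq:hook}
\lambda_h<h\quad\text{whenever $S^\lambda$ occurs in $\maps_r$ and $r\le r_0$.}
\end{equation}
Suppose that there is a non-zero alternating $\Phi\in\maps_{r_0}$.

We first shorten its arguments by Kemer's method (see \cite{belov_rowen}). Choose words $u_1,\dots,u_{r_0}$ in the generators with $\Phi(u_1,\dots,u_{r_0})\ne0$. Take $\sum|u_i|^2$ maximal among such choices with the same total length, and order the words so that $|u_1|\ge|u_2|\ge\cdots$.

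Assume that $|u_{h^2}|\ge h^2$. For $i\le h^2$ write $u_i=u_i'v_i$ with $|v_i|=i$. The lengths $|u_i'|$ strictly decrease and the lengths $|v_i|$ strictly increase. So every non-trivial permutation of the $v_i$ increases $\sum|u_i|^2$, and gives the value $0$. But $\varepsilon$, acting on the $v_i$, also gives $0$, and the coefficient of the identity in $\varepsilon$ is non-zero. This is a contradiction. Thus at most $h^2-1$ of the words have length at least $h^2$.

Let $V_\ell$ be the span of the words of length at most $\ell$, including $1$. Call a pair $(\ell,r)$ with $r\le r_0$ \emph{good} if some element of $\maps_r$ has the following two properties: it is non-zero on $V_\ell^r$, and its arguments can be divided into at most $h$ blocks in each of which it is alternating. Fixing $u_1,\dots,u_{h^2-1}$ shows that $(h^2-1,r_0-h^2+1)$ is good.

We claim that if $(\ell+1,r)$ is good, then $(\ell,r')$ is good for some $r'\ge r-mh^2$. Take a witness $\Psi$ and a non-zero value $\Psi(v_1b_1,\dots,v_rb_r)$, where $v_i\in V_\ell$ and $b_i\in\{1,a_1,\dots,a_m\}$. Split the blocks according to the value of $b_i$. The map
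\[(z_1,\dots,z_r)\mapsto\Psi(z_1b_1,\dots,z_rb_r)\]
is then alternating in at most $(m+1)h$ blocks, and is non-zero on $V_\ell^r$. Let $Q$ be the quotient of $\maps_r$ obtained by restriction to $V_\ell^r$. By Young's rule, $Q$ contains some $S^\lambda$ with $\lambda_1\le(m+1)h$. By \eqref{eq:hook}, at most $mh^2$ boxes of $\lambda$ lie outside its first $h$ columns. Choose a non-zero vector of $S^\lambda$ alternating in the columns, and lift it to an element of $\maps_r$ with the same property. Fixing suitably the arguments outside the first $h$ columns proves the claim.

Applying the claim $h^2-1$ times, we find a good pair $(0,r)$ with
\[r\ge r_0-(h^2-1)(1+mh^2)>h.\]
This is impossible, since $\dim V_0=1$ and some block has at least two elements.
\end{proof}

\begin{proofof}{Proposition~\ref{prop:capelli}}
In Lemma~\ref{lemma:smallp} we have $q\le ph$, which gives (i). For (ii) we may assume by Lemma~\ref{lemma:largep} that $0<p\le(m+1)h^4$. If $p>h$ then $q=p$, and otherwise $q\le h^2$. In both cases $h(q-1)\le(m+1)h^5$.
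\end{proofof}

\section{A filtration by modules over matrix concomitants}\label{sec:filtration}

Let $X_1,\dots,X_m$ be generic $k\times k$ matrices, and let $\varphi_k$ be the homomorphism on $\free_m$ with $x_i\mapsto X_i$. Denote by $R_{k,m}$ the algebra of polynomial functions in their entries that are invariant under simultaneous conjugation. Let $R_{k,m}^+$ be its ideal spanned by the elements of positive degree, and let $C_{k,m}=R_{k,m}\varphi_k(\free_m)$ be the algebra of concomitants. For $a\in\free_m$ define $\sigma_l(a)\in R_{k,m}$ by
\[\det\varphi_k(z+a)=\sum_{l=0}^k\sigma_l(a)z^{k-l}.\]
We use the following known facts.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[(i)] (Donkin \cite{donkin}) The algebra $R_{k,m}$ is generated by finitely many of the $\sigma_l(w)$, where $1\le l\le k$ and $w$ is a non-empty word.
\item[(ii)] (Vaccarino \cite{vaccarino}; see also \cite{deconcini_procesi}) Let $\gamma$ be a homogeneous polynomial map of degree $k$ from $\free_m$ to a commutative algebra $Z$, with $\gamma(1)=1$ and $\gamma(ab)=\gamma(a)\gamma(b)$. Then there is an algebra homomorphism $R_{k,m}\to Z$ with $\det\varphi_k(a)\mapsto\gamma(a)$.
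\item[(iii)] (Zubkov \cite{zubkov}; see \cite[Theorem 2.1]{domokos}) The kernel of $R_{k,m}\otimes\free_m\to C_{k,m}$ is generated by the elements $\sum_l(-1)^l\sigma_l(a)\otimes a^{k-l}$, where $a\in\free_m^+$.
\item[(iv)] (Domokos \cite[Corollaries 1.4 and 2.3]{domokos}) Every product of $(m+2)k^4$ factors from $X_1,\dots,X_m$ belongs to $R_{k,m}^+C_{k,m}$.
\end{itemize}
\end{theorem}

For an ideal $\Gamma$ of $\free_m$, let $I_k(\Gamma)$ be the ideal of $R_{k,m}$ generated by the $\sigma_l(a)$ with $a\in\Gamma$ and $1\le l\le k$.

\begin{proposition}\label{prop:filtration}
Let $B$ be a unital algebra satisfying the Capelli identity of order $t\ge2$. There are ideals
\[B=D_0\supset D_1\supset\cdots\supset D_{t^3}=0\]
with the following property. Let $\psi:\free_m\to B$ be a unital homomorphism, let $\Gamma\subset\ker\psi$ be an ideal, and let $g\in\free_m$ satisfy
\[\varphi_k(g)\in I_k(\Gamma)C_{k,m}\qquad\text{for }1\le k<t.\]
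Then $D_i\psi(g)\subset D_{i+1}$ for all $i<t^3$.
\end{proposition}

The action of determinants on doubly alternating polynomials used below is due to Razmyslov \cite{razmyslov} and Zubrilin \cite{zubrilin:sb}; see also \cite{belov_rowen}. We get a filtration of polynomial length by recording the sizes of all alternating sets in the error terms.

\begin{proof}
Let $\iota:\Lambda^kB\to B^{\otimes k}$ be the antisymmetrization map. For $\mathbf k=(k_1,\dots,k_t)$ let $E(\mathbf k)$ be the span of the elements
\[\Phi(\iota\xi_1\otimes\cdots\otimes\iota\xi_t),\qquad \Phi\in\maps_{k_1+\cdots+k_t},\quad\xi_j\in\Lambda^{k_j}B.\]
This is an ideal. It does not depend on the order of the $k_j$, and it is zero if some $k_j\ge t$. As $B$ is unital, it does not change when an entry $0$ is replaced by $1$. Define $D_i$ as the sum of the $E(\mathbf k)$ with positive entries and $\sum k_j^2\ge i$. Then $D_0=B$ and $D_{t^3}=0$.

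Take a non-zero summand $E(\mathbf k)$ of $D_i$. Its $t$ entries lie in $\{1,\dots,t-1\}$, so we may assume that $\mathbf k=(k,k,\mathbf k')$ with $1\le k<t$. Then
\begin{equation}\label{eq:errors}
E(k+1,k,\mathbf k')\subset D_{i+1},\qquad E(k+j,k-j,\mathbf k')\subset D_{i+1}\quad(1\le j\le k).
\end{equation}
Let $\MM$ be the span of the maps $\Psi:\Lambda^kB\otimes\Lambda^kB\otimes B\to B/D_{i+1}$ of the form
\[\Psi(\xi,\eta,y)=\Phi(\iota\xi\otimes\iota\eta\otimes\iota\xi_3\otimes\cdots\otimes\iota\xi_t\otimes y)+D_{i+1},\]
where $\Phi\in\maps_{k_1+\cdots+k_t+1}$ and $\xi_j\in\Lambda^{k_j}B$ are fixed. We show that $\MM$ is a right $C_{k,m}$-module.

\emph{Two relations.} By the first inclusion in \eqref{eq:errors}, every $\Psi\in\MM$ satisfies
\begin{equation}\label{eq:cramer}
\Psi(v_1\wedge\cdots\wedge v_k,\eta,y)=\sum_{s=1}^k\Psi(v_1\wedge\cdots\wedge y\wedge\cdots\wedge v_k,\eta,v_s),
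\end{equation}
where $y$ replaces $v_s$ in the $s$th summand. We claim that also
\begin{equation}\label{eq:symmetry}
\Psi(\xi,\eta,y)=\Psi(\eta,\xi,y).
\end{equation}
Fix $y$, and extend $\Psi$ by zero to
\[\Lambda^{2k}(B\oplus B)=\bigoplus_{j=-k}^k\Lambda^{k+j}B\otimes\Lambda^{k-j}B.\]
For $j\ge1$ consider the map
\[\Lambda^{k+j}B\otimes\Lambda^{k-j}B\to\Lambda^kB\otimes\Lambda^jB\otimes\Lambda^{k-j}B\to\Lambda^kB\otimes\Lambda^kB,\]
given by comultiplication and multiplication. Its composite with $\iota\otimes\iota$ equals $\iota\otimes\iota$ followed by a signed sum of place permutations. By \eqref{eq:errors}, $\Psi$ vanishes on its image. Up to sign, these maps are the components, from bidegree $(k+j,k-j)$ to bidegree $(k,k)$, of the automorphisms induced by $(v,w)\mapsto(v,w\pm v)$. So the extended $\Psi$ is invariant under these automorphisms. The same argument applies to $(v,w)\mapsto(v\pm w,w)$. Hence $\Psi$ is invariant under $(v,w)\mapsto(-w,v)$, which takes $\xi\otimes\eta$ to $\eta\otimes\xi$. This proves \eqref{eq:symmetry}.

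\emph{The action of $R_{k,m}\otimes\free_m$.} For $a\in\free_m$ and $y\in B$ write $ay=\psi(a)y$, and put $a(v_1\wedge\cdots\wedge v_k)=av_1\wedge\cdots\wedge av_k$. Define right operators on $\MM$ by
\[(\Psi\gamma(a))(\xi,\eta,y)=\Psi(a\xi,\eta,y),\qquad(\Psi\cdot a)(\xi,\eta,y)=\Psi(\xi,\eta,ay).\]
The second formula makes $\MM$ a right $\free_m$-module, and this action commutes with the $\gamma(a)$. The map $\gamma$ is multiplicative, and it is a homogeneous polynomial map of degree $k$. Applying \eqref{eq:symmetry} to $\Psi\gamma(a)$ and to $\Psi$ gives $\Psi(a\xi,\eta,y)=\Psi(\xi,a\eta,y)$. Using this for $\Psi$ and then for $\Psi\gamma(b)$, we get
\[\Psi(ab\xi,\eta,y)=\Psi(b\xi,a\eta,y)=\Psi(ba\xi,\eta,y).\]
So the operators $\gamma(a)$ commute. By Theorem~\ref{thm:known} (ii), $\MM$ is a right module over $R_{k,m}\otimes\free_m$, where $\sigma_l(a)$ acts as the coefficient of $z^{k-l}$ in $\gamma(z+a)$.

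\emph{The Cayley--Hamilton relation.} Apply \eqref{eq:cramer} to $\Psi\cdot a^j$, with $(z-a)v_s$ in place of $v_s$. For $\xi=v_1\wedge\cdots\wedge v_k$ this gives
\[(\Psi\gamma(z-a))(\xi,\eta,a^jy)=\sum_{s=1}^k\sum_{l=0}^{k-1}z^l\,\Psi(\xi_{s,l},\eta,a^j(z-a)v_s),\]
with certain $\xi_{s,l}\in\Lambda^kB$ not depending on $j$ or $z$. Set $\xi_{s,-1}=\xi_{s,k}=0$. The coefficient of $z^j$ on the right is
\[\sum_s\left(\Psi(\xi_{s,j-1},\eta,a^jv_s)-\Psi(\xi_{s,j},\eta,a^{j+1}v_s)\right).\]
These expressions sum to zero over $j=0,\dots,k$. Hence $\sum_l(-1)^l\sigma_l(a)\otimes a^{k-l}$ annihilates $\MM$. By Theorem~\ref{thm:known} (iii), $\MM$ is a $C_{k,m}$-module.

\emph{Conclusion.} For $a\in\Gamma$ we have $\gamma(z+a)=z^k$, so $I_k(\Gamma)$ annihilates $\MM$. Therefore $\Psi\cdot g=0$ for all $\Psi\in\MM$. Apply this to
\[\Psi(\xi,\eta,y)=\Phi(\iota\xi\otimes\iota\eta\otimes\iota\xi_3\otimes\cdots\otimes\iota\xi_t)\,y+D_{i+1}\]
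and put $y=1$. We obtain $E(\mathbf k)\psi(g)\subset D_{i+1}$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:type}}
By Proposition~\ref{prop:capelli}, the algebra $B=\F\oplus A$ satisfies the Capelli identity of order $t$, with the appropriate value of $t$. Proposition~\ref{prop:filtration} applies with $\Gamma=0$ to every $g\in\Id(M_{t-1})$, in any number of variables, and to every substitution $\psi$. So $\Id(M_{t-1})^{t^3}$ vanishes on $B$. By a consequence of Lewin's theorem \cite[Section 1.9]{giambruno_zaicev}, this is the ideal of identities of the block upper triangular matrices with $t^3$ diagonal blocks of size $t-1$. It therefore contains $\Id(M_{t^4})$.
\end{proofof}

\section{The valuative criterion}\label{sec:bs}

We write $\overline I$ for the integral closure of an ideal $I$ in a commutative ring.

\begin{lemma}\label{lemma:commutative}
Let $\F$ be algebraically closed and $v=(m+1)k^2$. Every ideal $I$ of $R=R_{k,m+1}$ satisfies $\overline{I^v}\subset I$.
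\end{lemma}

\begin{proof}
In characteristic zero, $R$ is a direct summand of a polynomial ring in $v$ variables. In that polynomial ring the statement is the Brian\c con--Skoda theorem \cite{lipman_sathaye}, and it descends to $R$.

In positive characteristic, the polynomial ring has a good filtration as a $GL_k$-module \cite{donkin}. By a theorem of Hashimoto \cite{hashimoto}, its ring of invariants $R$ is then strongly $F$-regular. So all ideals in localizations of $R$ are tightly closed. At a maximal ideal, $I$ has a reduction $I'$ generated by at most $\dim R\le v$ elements. By \cite[Theorem 5.4]{hochster_huneke}, the ideal $\overline{I^v}=\overline{(I')^v}$ lies in the tight closure of $I'$, which is $I'$.
\end{proof}

\begin{lemma}\label{lemma:entries}
Let $\varrho$ be an integral representation of dimension $k$, and let $S\subset\free_m^+$ be closed under multiplication. The entries of any product of $(k^2+2)k^4$ elements of $\varrho(S)$ have valuation at least $\nu_\varrho(S)$.
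\end{lemma}

\begin{proof}
By Nakayama's lemma, the $\OO$-span of $\varrho(S)$ is generated by $k^2$ elements $\varrho(s_1),\dots,\varrho(s_{k^2})$ with $s_i\in S$. It suffices to consider products of these. Non-empty words in the $s_i$ belong to $S$. So by Theorem~\ref{thm:known} (i), every element of $R_{k,k^2}^+$ takes a value of valuation at least $\nu_\varrho(S)$ at this tuple. Concomitants take values in $M_k(\OO)$ there. Now apply Theorem~\ref{thm:known} (iv).
\end{proof}

We shall also use that a matrix with an eigenvalue $\lambda$ has a characteristic coefficient $\sigma_l$, $l\ge1$, with $\nu(\sigma_l)\le l\nu(\lambda)$.

\medskip

\begin{proofof}{Theorem~\ref{thm:bs}}
Extending scalars preserves multilinear identities and does not increase $\nu_\varrho(\Gamma)$. So we may assume that $\F$ is algebraically closed. Let $g$ be a product of $L=e(m+1)t^9$ elements of $S$. We show that
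\begin{equation}\label{eq:goal}
\varphi_k(g)\in I_k(\Gamma)C_{k,m}\qquad\text{for }1\le k<t.
\end{equation}
Propositions~\ref{prop:capelli} and \ref{prop:filtration}, applied to $B=\free_m/\Gamma$, then show that any product of $t^3$ such elements lies in $\Gamma$. This is the assertion of the theorem.

Fix $k$. Following \cite{domokos}, we adjoin one more generic matrix and put
\[R=R_{k,m+1},\qquad I=I_k(\Gamma)R,\qquad v=(m+1)k^2,\qquad \tau=\tr(\varphi_k(g)X_{m+1}).\]
We claim that $\tau\in\overline{I^v}$. By the valuative criterion \cite[Theorem 6.8.3]{huneke_swanson}, it suffices to prove that $\nu(\tau)\ge v\,\nu(I)$ for each discrete valuation $\nu$ of the fraction field of $R$ that is non-negative on $R$.

Extend $\nu$ to a discrete valuation of the field $K$ generated by the entries of $X_1,\dots,X_{m+1}$, and let $\OO$ be its valuation ring. The words in these matrices span $M_k(K)$, and their traces lie in $\OO$. As the trace form is non-degenerate, the words span a finitely generated $\OO$-module. Hence they preserve a lattice in $K^k$. After a conjugation, which changes no invariant, all $X_i$ lie in $M_k(\OO)$. The first $m$ of them define an integral representation $\varrho$, and
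\[\nu(I)\le k\,\nu_\varrho(\Gamma)\le ke\,\nu_\varrho(S).\]
Since $L\ge (k^2+2)k^4\cdot vke$, Lemma~\ref{lemma:entries} gives
\[\nu(\tau)\ge vke\,\nu_\varrho(S)\ge v\,\nu(I).\]
This proves the claim, and Lemma~\ref{lemma:commutative} yields $\tau\in I$.

By Theorem~\ref{thm:known} (i), the elements of $R$ that are linear in $X_{m+1}$ have the form $\tr(cX_{m+1})$ with $c\in C_{k,m}$. Taking components linear in $X_{m+1}$, we therefore get
\[\tr(\varphi_k(g)X_{m+1})=\sum_ir_i\tr(c_iX_{m+1}),\qquad r_i\in I_k(\Gamma),\quad c_i\in C_{k,m}.\]
Thus $\varphi_k(g)=\sum r_ic_i$, which is \eqref{eq:goal}.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:main}}
Write $A=\free_m^+/\Gamma$, and replace $S$ by its preimage in $\free_m^+$. If $\lambda$ is an eigenvalue of $\varrho(s)$ with $s\in S$, then $\lambda^n$ is an eigenvalue of $\varrho(s^n)$, and $s^n\in\Gamma$. So \eqref{eq:criterion} holds with $e=n$.
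\end{proofof}

\begin{proofof}{Theorem~\ref{thm:radical}}
Write $A=\free_m^+/\Gamma$, and let $S$ be the preimage of $J(A)$. Fix $k<t$. In the polynomial ring in the $mk^2$ entries of $X_1,\dots,X_m$, let $I_0$ be the ideal generated by the $\sigma_l(a)$ with $1\le l\le k$, $a\in\Gamma$ and $\deg a\le D+2dt^2$. These generators have degree at most $\Delta$.

Take a zero of $I_0$ over $\overline\F$, and a composition factor $V$ of the corresponding representation. We claim that $\Gamma V=0$. Otherwise the image of $\free_m^+$ spans $\mathrm{End}(V)$ by Burnside's theorem, and already the non-empty words of length at most $k^2$ span it. Either a defining relation of $A$ acts non-trivially on $V$, or a defining identity fails in $\mathrm{End}(V)$. In the latter case, as $\F$ is infinite, it fails at some $\F$-linear combinations of these words. In both cases an element $r\in\Gamma$ of degree at most $\max(D,dk^2)$ acts non-trivially. Then $rw$ has non-zero trace on $V$ for some word $w$ of length at most $k^2$. But $rw$ acts nilpotently, since all $\sigma_l(rw)$ with $l\ge1$ belong to $I_0$. This proves the claim.

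The image of $A$ in $\mathrm{End}(V)$ is finite dimensional over $\F$. So the image of $J(A)$ spans a nilpotent ideal of $\mathrm{End}(V)$, which is zero. Hence $\sigma_l(s)$ vanishes at all zeros of $I_0$, for $s\in S$ and $l\ge1$.

Koll\'ar's theorem \cite{kollar} states that if an ideal of a polynomial ring in $u$ variables is generated in degree at most $\Delta$, where $\Delta\ge3$, then it contains the $\Delta^u$th power of every element of its radical. Thus $\sigma_l(s)^E\in I_0$ for $E=\Delta^{mt^2}$. Evaluating at an integral representation $\varrho$ of dimension $k$, we get $E\,\nu(\sigma_l(\varrho(s)))\ge\nu_\varrho(\Gamma)$. Therefore \eqref{eq:criterion} holds with $e=tE$, and Theorem~\ref{thm:bs} applies.
\end{proofof}

\section{Verbal ideals}\label{sec:verbal}

In this section $\OO\supset\F$ is a complete discrete valuation ring with maximal ideal $\mathfrak m$, fraction field $K$, and algebraically closed residue field. An \emph{order} in $M_k(K)$ is a unital $\OO$-subalgebra that is a finitely generated $\OO$-module and spans $M_k(K)$. We allow finite extensions of $K$, with the corresponding extension of scalars for orders. This does not change the semisimple quotient $\Lambda/\rad\,\Lambda$ of an order $\Lambda$.

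\begin{lemma}\label{lemma:orders}
Let $\Lambda$ be an order in $M_k(K)$, and let $1\le j<k$. After a finite extension of $K$ there are an order $\Omega\supset\Lambda$ and a non-zero $\pi\in\OO$ such that
\begin{itemize}
\item[(i)] $\pi^{k^4}\Omega\subset\Lambda$;
\item[(ii)] all values of $\Id(M_j)$ in $\Lambda$ belong to $\pi\Omega$;
\item[(iii)] $\Omega$ contains a system of non-zero matrix units $E_{ab}$, $1\le a,b\le j+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Lifting the matrix units of $\Lambda/\rad\,\Lambda$, we get a unital subalgebra $\Sigma\cong\prod_uM_{n_u}(\OO)$ of $\Lambda$. If some $n_u>j$, take $\Omega=\Lambda$ and $\pi=1$. Assume that all $n_u\le j$. We construct an order $\Lambda'\supset\Lambda$ and a non-zero $\theta\in\OO$ such that
\begin{equation}\label{eq:step}
\Lambda\subset\Sigma+\theta\Lambda',\qquad\theta^{k^2}\Lambda'\subset\Lambda,\qquad\dim(\Lambda'/\rad\,\Lambda')>\dim(\Lambda/\rad\,\Lambda).
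\end{equation}

Let $e_u$ be the first diagonal matrix unit in the $u$th factor of $\Sigma$. Choose finite spanning sets of all the modules $e_u\Lambda e_{u'}$. When $u=u'$, replace each chosen element $b$ by $b-\lambda e_u$, where $\lambda$ is an eigenvalue of $b$ on $e_uK^k$. We obtain elements $b_1,\dots,b_r$ with $\Lambda=\Sigma+\sum_i\Sigma b_i\Sigma$, and those in $e_u\Lambda e_u$ are singular on $e_uK^k$. Now $e_u\Sigma e_{u'}$ is $\OO e_u$ or $0$, according as $u=u'$ or not. It follows that
\begin{equation}\label{eq:words}
b_i\Sigma b_l\subset\OO b_ib_l,\qquad\tr(\Sigma w\Sigma)\subset\OO\,\tr(w)
\end{equation}
for every non-empty word $w$ in the $b_i$.

Take finitely many generators $\sigma_l(w)$ of $R_{k,r}$, and let $c\ge0$ be the minimum of $\nu(\sigma_l(w))/(l|w|)$ at the tuple $(b_1,\dots,b_r)$. If $c=\infty$, then $\tr(b_i\Lambda)=0$ by \eqref{eq:words}, so all $b_i$ are zero. Then $\Sigma=\Lambda\cong M_k(\OO)$, contrary to $j<k$. Thus $c$ is rational, and we may choose $\theta$ with $\nu(\theta)=c$.

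Put $b_i'=b_i/\theta$. All invariants of the tuple $(b'_i)$ lie in $\OO$, and some $\sigma_l(w)$ is a unit at this tuple. Let $\Lambda'$ be the $\OO$-algebra generated by $\Sigma$ and the $b_i'$. It contains $\Lambda$, and $\tr(\Lambda')\subset\OO$ by \eqref{eq:words}. So $\Lambda'$ is an order, and the first statement in \eqref{eq:step} is clear.

Filter $\Lambda'$ by the number of factors $b_i'$. The induced filtration of the $k^2$-dimensional algebra $\Lambda'/\mathfrak m\Lambda'$ increases strictly until it is exhaustive. By Nakayama's lemma, products with at most $k^2$ factors $b_i'$ span $\Lambda'$. This gives the second statement.

The map $\Sigma/\mathfrak m\Sigma\to\Lambda'/\rad\,\Lambda'$ is injective, because the radical contains no non-zero idempotent. Suppose that it is surjective. Then the corners $e_u(\Lambda'/\rad\,\Lambda')e_{u'}$ are zero for $u\neq u'$ and one-dimensional for $u=u'$. No $b_i'$ is invertible in a diagonal corner, so all $b_i'$ lie in $\rad\,\Lambda'$. But then all $\sigma_l(w)$ take values in $\mathfrak m$, a contradiction. This proves \eqref{eq:step}.

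Repeat the construction with $\Lambda'$ in place of $\Lambda$. After fewer than $k^2$ steps we reach an order $\Omega$ satisfying (iii). Let $\pi$ be an element of largest valuation among the $\theta$ that occur. Then (i) holds. At the step where $\pi$ occurs, $\Sigma$ satisfies the identities of $M_j(\F)$. By \eqref{eq:step}, their values in the order at that step lie in $\pi\Omega$. This order contains $\Lambda$, so (ii) follows.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:verbal}}
Write $A=\free_m^+/\Gamma$ and $S=\Id(M_j)\cap\free_m$. The ideal in the theorem is the image of $S$. As $\F$ is infinite, $A$ has a homogeneous identity $f$, of degree $d'\le d$, that fails in $M_{j+1}(\F)$. By Theorem~\ref{thm:bs} it suffices to check \eqref{eq:criterion} with $e=(3d+2)t^4$.

Let $\varrho$ be an integral representation of dimension $k<t$. Enlarging $\OO$ does not affect \eqref{eq:criterion}. Moreover, $\nu_\varrho(X)$ is the minimum of the corresponding numbers for the composition factors of $\varrho$. So we may assume that $\OO$ is as above and that $\varrho$ is absolutely irreducible. If $k\le j$ then $\nu_\varrho(S)=\infty$, so assume that $k>j$.

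Let $\Lambda$, $\Lambda^+$ and $G$ be the $\OO$-spans of $\varrho(\free_m)$, $\varrho(\free_m^+)$ and $\varrho(\Gamma)$. Since $\F$ is infinite, interpolation gives two facts. First, the values of $f$ in $\Lambda^+$ lie in $G$. Second, $\nu(\sigma_l(g))\ge l\nu_\varrho(\Gamma)$ for all $g\in G$, so the eigenvalues of elements of $G$ have valuation at least $\nu_\varrho(\Gamma)$.

Take $\Omega$, $\pi$ and $E_{ab}$ from Lemma~\ref{lemma:orders}. By (ii) we have $\nu_\varrho(S)\ge\nu(\pi)$. Put $\mu=\pi^{k^4}$ and $M=\sum\F E_{ab}$, so that $\mu M\subset\Lambda$. The ideal $\Lambda^+$ contains all commutators of $\Lambda$. For $a\ne b$ we have $E_{ab}=[E_{aa},E_{ab}]$ and $E_{aa}=E_{ab}E_{ba}$. Hence $\mu^3M\subset\Lambda^+$.

Since $f$ fails in $M$, we can write $E_{11}=u\,f(u_1,u_2,\dots)\,u'$ with $u,u',u_i\in M$. Therefore
\[\mu^{3d'+2}E_{11}=(\mu u)\,f(\mu^3u_1,\mu^3u_2,\dots)\,(\mu u')\in G.\]
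This element has the eigenvalue $\mu^{3d'+2}$. We conclude that
\[\nu_\varrho(\Gamma)\le(3d+2)k^4\nu(\pi)\le(3d+2)t^4\,\nu_\varrho(S),\]
as required.
\end{proofof}

\end{document}
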